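\documentclass[a4paper]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ah}{\mathcal{A}}
\newcommand{\Ban}{\mathcal{B}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Hec}{\mathcal{H}}
\newcommand{\MS}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\too}{\longrightarrow}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
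\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem{Cor}[Lem]{Corollary}

\title[Eisenstein torsion and definite unitary groups]{Eisenstein torsion and the homology of definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a totally definite special unitary group in $n$ variables, which is either defined over $\Q$ or quasi-split at all finite places.
In degrees that are small compared with $n$, the torsion in the homology of its group of rational points is governed by algebraic $K$-theory.

We show that $K$-theory controls the torsion primes in every degree.
More precisely, let $\ell$ be a prime outside an explicit finite set. Then inverting all places whose norm has order greater than $n$ modulo $\ell$ turns a congruence subgroup of $G$ into a $\Z_{(\ell)}$-acyclic group.
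We also prove that the associated quotients of Drinfeld's symmetric space have no Eisenstein $\ell$-torsion in their cohomology.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Borel and Yang computed the real cohomology of the group of rational points of a simply connected simple group over a number field (cf.~\cite{BY}).
Much less is known about the torsion in its homology.
It is accessible in degrees that are small compared with the rank, where homological stability relates it to algebraic $K$-theory (see \cite{Co} for definite unitary groups), and in some low degrees (see \cite{PR} and \cite{Hu}).

Consider, for instance, the group $\Gamma_N$ of unitary $3\times 3$ matrices of determinant one with entries in $\Z[\sqrt{-1},1/N]$.
For $i\geq 1$ the image $A_i(N)$ of the map
$$\HH_i(\Gamma_N,\Z)\too \HH_i(SU_3(\Q(\sqrt{-1})),\Z)$$
is finite by the theorem of Borel and Yang, and the target is the union of these images.
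Their proof says nothing about the order of $A_i(N)$.
Counting cells in a quotient of the Bruhat--Tits building only bounds its prime divisors by an exponential in a power of $N$.

Hecke operators away from $N$ act on $A_i(N)$ through their degrees.
So we are asking about torsion with the Hecke eigenvalues of the trivial representation, which we call \emph{Eisenstein}.
Calegari and Venkatesh relate Eisenstein torsion in the first homology of arithmetic $3$-manifolds to $K_2$ (cf.~\cite{CV}).
For inner forms of $SL_n$ over imaginary quadratic fields Venkatesh describes the Eisenstein part of the $\ell$-adic cohomology in terms of $K$-theory, provided that $\ell$ is large enough for the given level (cf.~\cite{Ve}).
This raises the question whether $K$-theory accounts for all primes at which Eisenstein torsion occurs, even far outside the stable range.

We give a positive answer for definite unitary groups of any rank, up to small primes and primes dividing the level.
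In the example the result says that, for all $i\geq 1$ and all $N$, every prime divisor of the order of $A_i(N)$ is at most $13$ or divides
\begin{align}\label{example}
\prod_{p\mid N}p\,(p^4-1)(p^6-1).
\end{align}
Note that $p^{2r}-1$ is the order of $K_{2r-1}(\F_{p^2})$.
In general, let $G$ be a totally definite special unitary group in $n$ variables attached to a CM field $E$, subject to the hypothesis of Section \ref{setup}.
We exclude finitely many primes $\ell$, among them the divisors of the orders of $K_2(\mathcal{O}_E),\ldots,K_{2n-2}(\mathcal{O}_E)$.
Let $\Ban$ be the set of all places below a prime of $E$ whose norm has order greater than $n$ modulo $\ell$.
Its density tends to $1$ with $\ell$.
Our main result (Theorem \ref{acyclic}) is that the corresponding $\Ban$-arithmetic group satisfies
$$\HH_i(\Gamma_{\Ban},\Z_{(\ell)})=0\quad\mbox{for all } i\geq 1.$$
The same method applies to projective varieties uniformized by Drinfeld's symmetric space.
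We show that the Eisenstein part of their $\Z_\ell$-cohomology is isomorphic to the cohomology of projective space (Theorem \ref{drinfeld}).
The theorems of Boyer \cite{Bo} and Caraiani--Scholze \cite{CS} exclude torsion for unitary Shimura varieties at generic systems of Hecke eigenvalues, whereas the system considered here is the least generic one.

Let us describe the argument.
By means of the building, the cohomology of an $S$-arithmetic subgroup of $G$ is computed by a complex of spaces of algebraic modular forms, and the Hecke operators away from $S$ act on this complex.
A Galois representation attached to an Eisenstein torsion class would be of no use, since it could not tell that class from the constants.
But the terms of the complex are free $\Z_\ell$-modules.
Hence, any Eisenstein class of positive degree forces a congruence between the constant function and a non-constant eigenform in characteristic zero.
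We rule out such congruences by Ribet's method (cf.~\cite{Ri}, and \cite{BC} for unitary groups), in the form of a d\'evissage which goes back to Fontaine \cite{Fo}.
The resulting Theorem \ref{nocongruence} extends to higher rank the necessary conditions for Eisenstein congruences in weight two due to Mazur \cite{Ma} and Ribet--Yoo \cite{Yo}.
It is a partial converse to the construction of such congruences on unitary groups by Martin and Wakatsuki \cite{MaW}.
Finally, every other system of eigenvalues is killed by inverting one more suitable place.

We do not determine the homology of the full group of rational points.
In particular, we prove nothing about its $\ell$-part for the excluded primes, or about the contribution of the places outside $\Ban$, which is non-zero (see Remark \ref{sharp}).

Section \ref{congruences} contains the Galois theoretic part of the proof.
In Section \ref{homology} we first compute the Eisenstein part of $S$-arithmetic cohomology.
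We then treat Steinberg coefficients and uniformized varieties, and we end with the acyclicity theorem.

\bigskip
\textbf{Notations.}
We write $\Fun(X,N)$ for the group of all maps from a set $X$ to an abelian group $N$, and $\varphi$ for Euler's function.
The absolute Galois group of a field $L$ is denoted by $\Gal_L$, the $\ell$-adic cyclotomic character by $\varepsilon$ and its reduction by $\omega$.
Frobenius elements are geometric, and $\varepsilon^{-j}$ has Hodge--Tate weight $j$.
The residue field of a finite place $w$ has $q_w$ elements.

\section{The setup}\label{setup}
Let $F$ be a totally real number field and $E$ a totally imaginary quadratic extension of $F$ with class number $h_E$.
Let $V$ be a totally positive definite hermitian space over $E$ of dimension $n\geq 2$, and put $G=SU(V)$.
We assume that
\begin{center}
$F=\Q$, or $G$ is quasi-split at all finite places.
\end{center}
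This holds automatically if $n$ is odd. It is only used in Theorem \ref{galois}.

Unless stated otherwise, places are finite places of $F$.
We call a place \emph{split} if it splits in $E$.
Let $\A^{\infty}$ be the ring of finite adeles of $F$ and $\A^{S,\infty}$ the ring of finite adeles away from a set of places $S$.
We put $G_v=G(F_v)$.

We fix a compact, open subgroup $K=\prod_v K_v\subseteq G(\A^\infty)$.
We also fix a non-empty finite set of places $R$ such that every $v\notin R$ is unramified in $E$ and $K_v$ is the stabilizer of a self-dual lattice.
For any set of places $S$, finite or not, we put
$$K^S=\prod_{v\notin S}K_v\quad\mbox{and}\quad \Gamma_S=\left\{\gamma\in G(F)\mid \gamma\in K_v\ \mbox{for all}\ v\notin S\right\}.$$

\begin{Def}
Let $\ell$ be a prime.
A place $v$ is called banal if $v\nmid\ell$ and $q_w^r\not\equiv 1 \bmod \ell$ for all places $w\mid v$ of $E$ and all $1\leq r\leq n$.
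We write $\Ban$ for the set of banal places.
The prime $\ell$ is called regular if
\begin{enumerate}[(R1)]
\item\label{R1} $\ell$ is unramified in $E$ and $\varphi(\ell-1)\geq 2n-1$,
\item\label{R2} every place in $R$ is banal, and
\item\label{R3} $\ell$ divides neither $h_E$ nor the order of $K_{2r}(\mathcal{O}_E)$ for any $1\leq r\leq n-1$.
\end{enumerate}
\end{Def}

The groups $K_{2r}(\mathcal{O}_E)$, $r\geq 1$, are finite by theorems of Quillen and Borel.
Hence, all but finitely many primes are regular.
Except in Corollary \ref{primes}, $\ell$ denotes a fixed regular prime.

By (R\ref{R1}) we have $\ell-1\geq 4n-2$, and $\omega\colon\Gal_E\to\F_\ell^\ast$ is surjective.
Chebotarev's theorem shows that $\Ban$ contains infinitely many split places and that its complement has density at most $n(n+1)/(\ell-1)$.

\section{Eisenstein congruences}\label{congruences}
Throughout this section $\Sigma$ is a finite set of places with $R\subseteq\Sigma\subseteq\Ban$.

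\subsection{Galois representations}
We introduce algebraic modular forms on $G$ and recall the Galois representations attached to them.

Let $U=U_\Sigma\times K^\Sigma$, where $U_\Sigma$ is an arbitrary compact, open subgroup of $\prod_{v\in\Sigma}G_v$.
For a $\Z_\ell$-module $N$ we put
$$\Ah(U,N)=\Fun(G(F)\backslash G(\A^\infty)/U,N).$$
The double quotient is finite. Therefore, $\Ah(U,\Z_\ell)$ is free of finite rank and $\Ah(U,N)=\Ah(U,\Z_\ell)\otimes_{\Z_\ell}N$.

Let $\T^\Sigma$ be the tensor product of the spherical Hecke algebras $\Hec_v=\Z_\ell[K_v\backslash G_v/K_v]$ over all split places $v\notin\Sigma$ with $v\nmid \ell$.
This commutative ring acts on $\Ah(U,N)$, and it acts on constant functions through the degree $\deg\colon\T^\Sigma\to\Z_\ell$.
We define the Eisenstein maximal ideal as
$$\m=\ker(\T^\Sigma\xrightarrow{\deg}\Z_\ell\too\F_\ell).$$
Over the complex numbers Hecke operators are normal with respect to the $L^2$-product. Thus, $\Ah(U,\overline{\Q}_\ell)$ has a basis of eigenvectors.

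For $v$ as above, a place $w\mid v$ of $E$ identifies $G_v$ with $SL_n(E_w)$.
By the Satake isomorphism a homomorphism from $\Hec_v$ to $\overline{\Q}_\ell$ or $\overline{\F}_\ell$ is the same as a semisimple conjugacy class in $PGL_n$ over that field, and this is compatible with reduction.
The degree corresponds to the class of $\diag(1,q_w,\ldots,q_w^{n-1})$.

\begin{Thm}\label{galois}
Let $\lambda\colon\T^\Sigma\to\overline{\Q}_\ell$ be a system of eigenvalues occurring in $\Ah(U,\overline{\Q}_\ell)$.
There exists a continuous representation $\rho\colon\Gal_E\to GL_n(\overline{\Q}_\ell)$ such that
\begin{enumerate}[(a)]
\item\label{gala} $\rho$ is unramified at all places that lie neither above $\Sigma$ nor above $\ell$,
\item\label{galb} $\rho$ is crystalline at all places above $\ell$, with Hodge--Tate weights in $\{0,\ldots,n-1\}$, and
\item\label{galc} if $w\nmid\ell$ lies above a split place $v\notin\Sigma$, the semisimple part of $\rho(\Frob_w)$ represents the Satake parameter of $\lambda|_{\Hec_v}$.
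\end{enumerate}
\end{Thm}
\begin{proof}
We only have to reduce to a group for which this is in the literature.
Let $\widetilde{G}$ be the unitary group of $V$ if $F\neq\Q$, and its unitary similitude group if $F=\Q$.
Let $\nu\colon\widetilde{G}\to\widetilde{G}/G$ be the projection.
In both cases a compact subgroup of $(\widetilde{G}/G)(\A^\infty)$ contains only finitely many rational points.
For $v\notin\Sigma$ let $\widetilde{K}_v\subseteq\widetilde{G}(F_v)$ be the stabilizer of the lattice defining $K_v$.
Since $\Sigma$ is non-empty, there is a compact, open subgroup $\widetilde{U}=\widetilde{U}_\Sigma\times\prod_{v\notin\Sigma}\widetilde{K}_v$ such that $U'=\widetilde{U}\cap G(\A^\infty)$ is contained in $U$ and $\nu(\widetilde{U})$ contains no non-trivial rational point.
Then the map
$$G(F)\backslash G(\A^\infty)/U'\too\widetilde{G}(F)\backslash\widetilde{G}(\A^\infty)/\widetilde{U}$$
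is injective, and so restriction of functions is surjective.
If $v\notin\Sigma$ is split and $g\in G_v$ is diagonal, coset representatives for $K_vgK_v/K_v$ are also representatives for $\widetilde{K}_vg\widetilde{K}_v/\widetilde{K}_v$.
Thus, restriction is Hecke equivariant.
It follows that $\lambda$ comes from an automorphic representation $\pi$ of $\widetilde{G}$ which is trivial at infinity and unramified outside $\Sigma$.

We apply Corollaire 5.3 of \cite{La} if $F\neq\Q$, and Theorem A.1 of \cite{Sh} if $F=\Q$.
They provide an automorphic representation $\Pi$ of $GL_n$ over $E$ with the following properties: it is an isobaric sum of conjugate self-dual discrete representations, it has the infinitesimal character of the trivial representation, and outside $\Sigma$ it is (the $GL_n$-part of) the unramified base change of $\pi$.
By \cite{MW} it is an isobaric sum of character twists of conjugate self-dual, regular algebraic, cuspidal representations.
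Theorem 3.2.3 of \cite{CH} attaches Galois representations to these.
They have the Hodge--Tate weights prescribed by the infinitesimal character, match the Satake parameters at unramified places away from $\ell$, and are crystalline at unramified places above $\ell$.
We take for $\rho$ the direct sum of their twists which corresponds to $\Pi\otimes|\det|^{(1-n)/2}$.
\end{proof}

\subsection{Splitting of extensions}
We show that half of all extensions between powers of $\omega$ cannot occur inside the representations of Theorem \ref{galois}.

Let $L$ be an unramified extension of $\Q_\ell$ of degree $f$.
Let $\omega_f$ be a fundamental character of level $f$ of its inertia group, so that $\omega=\omega_f^{1+\ell+\cdots+\ell^{f-1}}$ on inertia.
We say that a character has \emph{digits} $(k_a)_{0\leq a<f}$ if $0\leq k_a\leq\ell-2$ and its restriction to inertia is $\omega_f^{-\sum_a k_a\ell^a}$.
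Digits are unique if they exist.
A finite $\Gal_L$-module is called \emph{admissible} if it is a subquotient of a lattice in a crystalline representation with Hodge--Tate weights in $\{0,\ldots,n-1\}$.

\begin{Lem}\label{local}
\begin{enumerate}[(a)]
\item\label{locala} An admissible character of $\Gal_L$ with values in a finite field of characteristic $\ell$ has digits in $\{0,\ldots,n-1\}$.
\item\label{localb} Let $0\leq i<j\leq n-1$. Every exact sequence
$$0\too\F_\ell(-j)^a\too M\too\F_\ell(-i)^b\too 0$$
of $\F_\ell[\Gal_L]$-modules with $M$ admissible splits.
\end{enumerate}
\end{Lem}
\begin{proof}
The first claim is a case of Th\'eor\`eme 5.3 of \cite{FL}.

For the second one we use the category of Fontaine--Laffaille modules (see \cite{FL}, and Section 2.4.1 of \cite{CHT} for the covariant normalization).
Its objects are $\mathcal{O}_L$-modules $D$ of finite length with a filtration $D=\Fil^0\supseteq\cdots\supseteq\Fil^{\ell-1}=0$ and semilinear maps $\phi_c\colon\Fil^c\to D$, whose images generate $D$ and which satisfy $\phi_c|_{\Fil^{c+1}}=\ell\phi_{c+1}$.
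Morphisms are strict for the filtrations.
There is an exact, fully faithful, covariant functor to $\Gal_L$-modules whose essential image contains all admissible modules.
The object corresponding to $\F_\ell(-j)$ has its only filtration jump at $j$.

Hence, our sequence comes from an exact sequence $0\to D'\to D\to D''\to 0$ with $\ell D=0$, $\Fil^iD=D$ and $\Fil^{i+1}D=D'$.
The map $\phi_i$ vanishes on $D'$ and is bijective on $D''$.
Therefore, $\phi_i(D)$ is a complement to $D'$.
It is stable under $\phi_i$ and thus defines a subobject which maps isomorphically onto $D''$.
\end{proof}

\begin{Lem}\label{selmer}
Let $1\leq r\leq n-1$ and let $k$ be a finite extension of $\F_\ell$.
A class $c\in\HH^1(E,k(-r))$ vanishes if it is trivial at all places above $\ell$ and unramified at all places that lie neither above $\Sigma$ nor above $\ell$.
\end{Lem}
\begin{proof}
We may assume that $k=\F_\ell$.
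Let $w$ be a place above $\Sigma$.
Since $q_w^r$ and $q_w^{r+1}$ are not congruent to $1$ modulo $\ell$, the groups $\HH^0(E_w,\F_\ell(-r))$ and $\HH^0(E_w,\F_\ell(r+1))$ vanish.
Local duality and the Euler characteristic formula give $\HH^1(E_w,\F_\ell(-r))=0$.
So, with $\mathcal{O}'=\mathcal{O}_E[1/\ell]$, the class $c$ lies in the kernel of
$$\HH^1(\mathcal{O}',\F_\ell(-r))\too\bigoplus_{w\mid\ell}\HH^1(E_w,\F_\ell(-r)).$$
By Poitou--Tate duality this kernel is dual to a subgroup of
$$\HH^2(\mathcal{O}',\F_\ell(r+1))=\HH^2(\mathcal{O}',\Z_\ell(r+1))/\ell.$$
By Soul\'e \cite{So} and Dwyer--Friedlander (\cite{DF}, Theorem 8.7) the group $\HH^2(\mathcal{O}',\Z_\ell(r+1))$ is a quotient of $K_{2r}(\mathcal{O}')\otimes\Z_\ell=K_{2r}(\mathcal{O}_E)\otimes\Z_\ell$.
The latter is zero by (R\ref{R3}).
\end{proof}

\subsection{Rigidity}
We prove two rigidity statements for Galois representations.
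The first one lifts a decomposition into characters from characteristic $\ell$ to characteristic $0$.
The second one recognizes such a decomposition from Frobenius elements at banal places alone.
We write $\bar{\rho}$ for the semisimplified reduction of a representation $\rho$.

\begin{Pro}\label{lifting}
Let $\rho\colon\Gal_E\to GL_n(\overline{\Q}_\ell)$ be a continuous representation with properties \eqref{gala} and \eqref{galb} of Theorem \ref{galois}.
Suppose that $\bar{\rho}\cong\bigoplus_{j=0}^{n-1}\chi\omega^{-j}$ for some character $\chi$, and let $[\chi]$ be the Teichm\"uller lift of $\chi$.
Then the semisimplification of $\rho$ is $\bigoplus_{j=0}^{n-1}[\chi]\varepsilon^{-j}$.
\end{Pro}
\begin{proof}
Let $w\mid\ell$.
By Lemma \ref{local} \eqref{locala} the character $\chi$ has digits $0\leq k_a\leq n-1$ at $w$.
Since $2n-2\leq\ell-2$, the digits of $\chi\omega^{1-n}$ are the numbers $k_a+n-1$.
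These are at most $n-1$ by the same lemma, so $\chi$ is unramified at $w$.
Hence, twisting by $[\chi]^{-1}$ preserves both properties, and we may assume that $\chi=1$.

Let $T$ be a stable lattice over the valuation ring $\mathcal{O}$ of a finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $k$.
The simple subquotients of $T$ are the pairwise non-isomorphic modules $k(-j)$, $0\leq j\leq n-1$.
We call $j$ the weight of $k(-j)$.
Consider a subquotient $M$ of $T$ that fits into an exact sequence
$$0\too k(-j)\too M\too k(-i)\too 0$$
with $i<j$.
Multiplication by $\varpi$ induces an equivariant map $k(-i)\to k(-j)$, so $\varpi M=0$.
Thus, $M$ defines a class in $\HH^1(E,k(i-j))$.
At places above $\ell$ the sequence splits over $\F_\ell$ by Lemma \ref{local} \eqref{localb}.
The splitting is $k$-linear because its image is the $\omega^{-i}$-eigenspace.
Lemma \ref{selmer} now shows that the sequence splits globally.

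By repeatedly swapping adjacent factors we see that every finite subquotient $M$ of $T$ has a composition series in which the weights do not decrease from bottom to top.
Let $M_{\leq j}$ be the step of this series which consists of all factors of weight at most $j$.
It is the largest submodule of $M$ whose constituents all have weight at most $j$.
So $M\mapsto M_{\leq j}$ is a left exact functor, and it is exact by counting lengths.
The same then holds for $\gr_j(M)=M_{\leq j}/M_{\leq j-1}$.

The module $\gr_j(T/\varpi^m)$ has length $m$, and its reduction modulo $\varpi$ is the line $\gr_j(T/\varpi)$.
It is therefore free of rank one over $\mathcal{O}/\varpi^m$.
Passing to the limit over $m$ we obtain characters $\chi_j\colon\Gal_E\to\mathcal{O}^\ast$ lifting $\omega^{-j}$ such that $\rho$ and $\bigoplus_j\chi_j$ have the same characteristic polynomials.

Each $\chi_j$ is a subquotient of $\rho$, and hence crystalline at every $w\mid\ell$ with labelled Hodge--Tate weights in $\{0,\ldots,n-1\}$.
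On inertia a crystalline character is the product of the conjugates of the Lubin--Tate character raised to the negatives of its labelled weights.
So these weights are the digits of its reduction $\omega^{-j}$, that is, they are all equal to $j$.
Thus, $\psi=\chi_j\varepsilon^{j}$ is unramified above $\ell$.
The image of $\psi$ is a pro-$\ell$ group and $q_w\not\equiv 1\bmod\ell$ for all $w$ above $\Sigma$.
By local class field theory $\psi$ is unramified everywhere.
It is trivial because $\ell\nmid h_E$.
\end{proof}

\begin{Lem}\label{recognition}
Let $\sigma\colon\Gal_E\to GL_n(\overline{\F}_\ell)$ be a continuous semisimple representation.
Suppose that the eigenvalues of $\sigma(g)$ are proportional to $(1,\omega(g)^{-1},\ldots,\omega(g)^{1-n})$ whenever $\omega(g)$ generates $\F_\ell^\ast$.
Then $\sigma\cong\bigoplus_{j=0}^{n-1}\chi\omega^{-j}$ for some character $\chi$.
\end{Lem}
\begin{proof}
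Put $H=\ker\omega$ and choose $g$ such that $t=\omega(g)$ generates $\F_\ell^\ast$.
Let $\tau$ be the semisimplification of $\sigma\otimes\sigma^\vee$.
By Clifford's theorem it is a semisimple $H$-module.
So we have a decomposition $\tau=\tau^H\oplus\tau'$ of Galois modules, where $\tau'|_H$ has no trivial constituent.

Let $m$ be prime to $\ell-1$.
By assumption the trace of $g^mh$ on $\tau$ is independent of $h\in H$.
The same is clearly true for $\tau^H$, and thus for $\tau'$.
By the density theorem there is an element $\sum_h a_hh\in\overline{\F}_\ell[H]$ with $\sum_ha_h=1$ which kills $\tau'$.
We get
$$\tr\tau'(g^m)=\sum_ha_h\tr\tau'(g^mh)=0.$$
The eigenvalues of $\tau'(g)$ are among the pairwise distinct elements $t^j$, $|j|\leq n-1$, and their multiplicities satisfy $0\leq m_j\leq n<\ell$.
We have just seen that $\sum_jm_jX^j$ vanishes at all generators of $\F_\ell^\ast$.
There are at least $2n-1$ of those by (R\ref{R1}). So all $m_j$ vanish and $\tau'=0$.

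It follows that $\sigma(h)$ has a single eigenvalue for every $h\in H$.
Hence, the image of $H$ in $PGL_n(\overline{\F}_\ell)$ is a finite $\ell$-group, and $\sigma(H)$ is the product of a group of scalars and a normal $\ell$-subgroup.
This subgroup is trivial since $\sigma|_H$ is semisimple.
As $\Gal_E/H$ is cyclic, $\sigma$ is a sum of characters which agree on $H$.
Each of them is determined by its value at $g$, and the claim follows.
\end{proof}

\subsection{Congruences with the constant function}
We combine the previous results to isolate the trivial representation integrally.

\begin{Thm}\label{nocongruence}
Let $U=U_\Sigma\times K^\Sigma$ be as above.
\begin{enumerate}[(a)]
\item\label{nca} The localization $\Ah(U,\Z_\ell)_\m$ is the module of constant functions.
\item\label{ncb} Let $\n\neq\m$ be a maximal ideal of $\T^\Sigma$ in the support of $\Ah(U,\Z_\ell)$.
Then there exist a split, banal place $v\notin\Sigma$ and $t\in\Hec_v$ such that $t-\deg(t)\notin\n$.
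\end{enumerate}
\end{Thm}
\begin{proof}
Let $\n$ be a maximal ideal in the support which contains $t-\deg(t)$ for all $t\in\Hec_v$ and all split, banal $v\notin\Sigma$.
The localization $\Ah(U,\Z_\ell)_\n$ is a non-zero direct summand of $\Ah(U,\Z_\ell)$.
Both claims follow once we show that every eigenvector $\Phi\in\Ah(U,\Z_\ell)_\n\otimes\overline{\Q}_\ell$ is constant.

Let $\lambda$ be the system of eigenvalues of $\Phi$ and $\rho$ the representation of Theorem \ref{galois}.
Let $g\in\Gal_E$ be such that $\omega(g)$ generates $\F_\ell^\ast$.
By Chebotarev's theorem there is a place $w\nmid\ell$ above a split place $v\notin\Sigma$ such that $\Frob_w$ and $g$ have conjugate images under $\bar{\rho}\oplus\omega$.
The order of $q_w\equiv\omega(g)^{-1}$ modulo $\ell$ is $\ell-1>n$, so $v$ is banal.
Thus, $\lambda$ is congruent to the degree on $\Hec_v$, and the eigenvalues of $\bar{\rho}(g)$ are proportional to $(1,q_w,\ldots,q_w^{n-1})$.

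We may therefore apply Lemma \ref{recognition} to $\bar{\rho}$, and then Proposition \ref{lifting} to $\rho$.
By Theorem \ref{galois} \eqref{galc} we conclude that $\lambda=\deg$.

Now view $\Phi$ as a complex-valued function via an isomorphism $\overline{\Q}_\ell\cong\C$, and pick a split place $v\notin\Sigma$, $v\nmid\ell$.
For every $x\in G_v$ the function $\Phi$ is the average of its right translates by the cosets in $K_vxK_v/K_v$.
All these translates have the same $L^2$-norm as $\Phi$, so they are equal to $\Phi$.
Hence, $\Phi$ is right invariant under $G_v$.
By strong approximation $G(F)G_v$ is dense in $G(\A^\infty)$, and so $\Phi$ is constant.
\end{proof}

\begin{Rem}
Conditions like (R\ref{R2}) and (R\ref{R3}) cannot be avoided here.
Prime divisors of the numerator of the mass produce congruences with the constant function (see \cite{MaW}), and the mass is built from special values of $L$-functions and from orders of finite reductive groups.
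\end{Rem}

\section{Homology of $S$-arithmetic groups}\label{homology}
\subsection{Eisenstein cohomology}
We compute the localization at $\m$ of the cohomology of $\Gamma_S$.
We use the adelic description of $S$-arithmetic cohomology of Spie\ss~\cite{Sp} and Gehrmann (\cite{Ge}, Section 3).
As in these articles, we resolve the coefficients at $S$ by compactly induced representations and then pass to a component for the Hecke operators away from $S$.

Let $S\subseteq\Ban$ be a finite set which contains a split place, and put $\Sigma=S\cup R$.
For a $\Z_\ell$-module $N$ we define
$$\Co^S(N)=\Fun(G(\A^{S,\infty})/K^S,N)\quad\mbox{and}\quad\MS^i(S,N)=\HH^i(G(F),\Co^S(N)).$$
The algebra $\T^\Sigma$ acts on $\Co^S(N)$ by $G(F)$-equivariant maps, and hence on $\MS^i(S,N)$.
By strong approximation $G(F)$ acts transitively on $G(\A^{S,\infty})/K^S$.
So Shapiro's Lemma yields
\begin{align}\label{shapiro}
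\MS^i(S,N)\cong\HH^i(\Gamma_S,N).
\end{align}
For $S\subseteq S'$ the inclusion $\Co^{S'}(N)\subseteq\Co^S(N)$ induces the restriction from $\Gamma_{S'}$ to $\Gamma_S$.

\begin{Lem}\label{coinduced}
Let $U\subseteq G(\A^\infty)$ be a compact, open subgroup and $N$ a $\Z_\ell$-module.
Then $\HH^i(G(F),\Fun(G(\A^\infty)/U,N))=0$ for all $i\geq 1$.
\end{Lem}
\begin{proof}
Since $G$ is totally definite, the stabilizers in $G(F)$ of the points of $G(\A^\infty)/U$ are finite.
Their orders are prime to $\ell$, because the $\ell$-th cyclotomic polynomial is irreducible over $E$ and has degree greater than $n$.
We conclude by Shapiro's Lemma.
\end{proof}

Let $G_S=\prod_{v\in S}G_v$.
Its Bruhat--Tits building is a contractible polysimplicial complex.
Since $G$ is simply connected, a closed chamber $\Delta$ is a strict fundamental domain for $G_S$.
The stabilizer $K_\sigma$ of a face $\sigma$ of $\Delta$ is compact and open, and it fixes $\sigma$ pointwise.

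\begin{Pro}\label{building}
Let $N$ be a $\Z_\ell$-module.
\begin{enumerate}[(a)]
\item\label{builda} As a $\T^\Sigma$-module, $\MS^\ast(S,N)$ is the cohomology of the complex with terms
$$C^j(N)=\bigoplus_{\sigma\subseteq\Delta,\ \dim\sigma=j}\Ah(K_\sigma\times K^S,N),$$
whose differentials are the signed sums of the natural inclusions.
\item\label{buildb} We have $\MS^0(S,N)_\m=N$ and $\MS^i(S,N)_\m=0$ for all $i\geq 1$.
\end{enumerate}
\end{Pro}
\begin{proof}
The cellular chain complex of the building is a resolution of $\Z$ by the $\Z$-free $G_S$-modules $\bigoplus_{\dim\sigma=j}\Z[G_S/K_\sigma]$.
Applying $\Hom_\Z(-,\Co^S(N))$ gives a $\T^\Sigma$-equivariant resolution of the $G(F)$-module $\Co^S(N)$ with terms
$$\bigoplus_{\dim\sigma=j}\Fun(G(\A^\infty)/(K_\sigma\times K^S),N).$$
These are acyclic by Lemma \ref{coinduced}, and their invariants form the complex $C^\bullet(N)$.

By Theorem \ref{nocongruence} \eqref{nca} the localization $C^\bullet(N)_\m$ is the subcomplex of constant functions.
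This is the cellular cochain complex of the contractible space $\Delta$ with coefficients in $N$.
\end{proof}

\subsection{Steinberg coefficients}
We extend the computation to non-trivial coefficients at a single place and apply it to uniformized varieties.
The results of this section are not used in Section \ref{acyclicity}.

Let $v$ be a split, banal place of residue characteristic $p$, and put $S=\{v\}$ and $\Sigma=S\cup R$.
We identify $G_v$ with $SL_n(F_v)$ and take $\Ext$-groups in the category of smooth $\F_\ell$-representations.
For a smooth $\F_\ell[G_v]$-module $W$ we put
$$\MS^i(W)=\HH^i(G(F),\Hom(W,\Co^S(\F_\ell))).$$

\begin{Lem}\label{ext}
If $W$ is finitely generated, then $\MS^i(W)$ is finite-dimensional and
$$\MS^i(W)_\m\cong\Ext^i_{G_v}(W,\F_\ell).$$
\end{Lem}
\begin{proof}
Subrepresentations of finitely generated smooth $\F_\ell[G_v]$-modules are finitely generated (combine Th\'eor\`eme 1.3 of \cite{Da2} with Corollary 1.3 of \cite{DHKM}).
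So $W$ has a resolution $P_\bullet$ by finite sums of modules $\F_\ell[G_v/U_v]$, where $U_v$ is an open pro-$p$ subgroup.
These modules are projective.
By Lemma \ref{coinduced} the groups $\MS^i(W)$ are computed by the $G(F)$-invariants of $\Hom(P_\bullet,\Co^S(\F_\ell))$.
This is a complex of finite sums of the finite-dimensional spaces $\Ah(U_v\times K^S,\F_\ell)$.
By Theorem \ref{nocongruence} \eqref{nca} its localization at $\m$ is the subcomplex $\Hom_{G_v}(P_\bullet,\F_\ell)$ of constant functions.
\end{proof}

For a standard parabolic subgroup $P\subseteq G_v$ let
$$\St_P=\Ind_P^{G_v}\F_\ell\Big/\sum_{Q\supsetneq P}\Ind_Q^{G_v}\F_\ell$$
be the generalized Steinberg representation, where induction is smooth and unnormalized.
It is finitely generated.
The next lemma is a special case of computations of Dat \cite{Da1} and Orlik \cite{Or}.
We give the argument to make clear that our assumption on $v$ suffices.

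\begin{Lem}\label{steinberg}
Suppose that $P$ has $j+1$ diagonal blocks.
Then $\Ext^i_{G_v}(\St_P,\F_\ell)$ is one-dimensional for $i=j$ and zero otherwise.
\end{Lem}
\begin{proof}
For $P=G_v$ this follows from Lemma \ref{ext} and Proposition \ref{building} \eqref{buildb}.
In general, by \S 6, Proposition 13 of \cite{SS} there is an exact sequence
$$0\too\F_\ell\too I_1\too\cdots\too I_j\too\St_P\too 0,$$
where $I_a$ is the sum of the $\Ind_Q^{G_v}\F_\ell$ over all $Q\supseteq P$ with $a+1$ blocks.
So it is enough to show that $\Ext^\ast_{G_v}(\Ind_Q^{G_v}\F_\ell,\F_\ell)=0$ for $Q\neq G_v$.

Let $M$ be the standard Levi subgroup of $Q$, with blocks of size $n_1,\ldots,n_s$, and let $\delta$ be the modulus character of $Q$.
Passing to contragredients and using Frobenius reciprocity we get
$$\Ext^\ast_{G_v}(\Ind_Q^{G_v}\F_\ell,\F_\ell)\cong\Ext^\ast_{G_v}(\F_\ell,\Ind_Q^{G_v}\delta)\cong\Ext^\ast_M(\F_\ell,\delta).$$
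Let $M^0\subseteq M$ be the open, normal subgroup of elements all of whose blocks have unit determinant.
It acts on the reduced building of $M$ with a chamber as strict fundamental domain.
The stabilizers are compact, and their pro-orders are prime to $\ell$ since $v$ is banal.
Thus, $M^0$ has no higher cohomology with $\F_\ell$-coefficients, and the last group above equals $\HH^\ast(M/M^0,\delta)$.

Consider the diagonal matrix with one entry a uniformizer in the first block, one entry its inverse in the second block, and all other entries $1$.
The value of $\delta$ on it is $q_v^{-(n_1+n_2)}\neq 1$.
So $\delta$ is a non-trivial character of the abelian group $M/M^0$, and its cohomology vanishes.
\end{proof}

Assume now that $\Gamma_{\{v\}}$ is torsion-free.
Let $\Omega$ be the complement of all $F_v$-rational hyperplanes in $\mathbb{P}^{n-1}$.
The quotient
$$X=\Gamma_{\{v\}}\backslash\Omega=G(F)\backslash\left(\Omega\times G(\A^{S,\infty})/K^S\right)$$
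is a smooth projective variety over $F_v$.
The algebra $\T^\Sigma$ acts on it by finite \'etale correspondences through the second factor.
We write $\HH^i(X,-)$ for its geometric \'etale cohomology.

\begin{Thm}\label{drinfeld}
The module $\HH^i(X,\Z_\ell)_\m$ is free of rank one if $i$ is even and $0\leq i\leq 2n-2$. It vanishes for all other $i$.
\end{Thm}
\begin{proof}
By Schneider and Stuhler (\cite{SS}, \S 3, Theorem 1 and \S 4) the geometric cohomology $\HH^j(\Omega,\F_\ell)$ vanishes for $j\geq n$.
For $0\leq j\leq n-1$ it is isomorphic to $\Hom(\St_{P_j},\F_\ell)$, where $P_j$ is a parabolic subgroup with $j+1$ blocks.
Hence, the covering spectral sequence (\textit{loc.~cit.}, \S 5) takes the form
$$E_2^{i,j}=\MS^i(\St_{P_j})\Longrightarrow\HH^{i+j}(X,\F_\ell).$$
It is $\T^\Sigma$-equivariant, since Hecke operators act $G(F)$-equivariantly through the discrete factor $G(\A^{S,\infty})/K^S$.
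By Lemma \ref{ext} and Lemma \ref{steinberg} the localization $(E_2^{i,j})_\m$ is one-dimensional for $0\leq i=j\leq n-1$ and zero otherwise.
So $\HH^i(X,\F_\ell)_\m$ is one-dimensional for $i=0,2,\ldots,2n-2$ and zero otherwise.
The claim follows from the exact sequences
$$0\too\HH^i(X,\Z_\ell)_\m/\ell\too\HH^i(X,\F_\ell)_\m\too\HH^{i+1}(X,\Z_\ell)_\m[\ell]\too 0$$
and Nakayama's Lemma.
\end{proof}

\subsection{Acyclicity}\label{acyclicity}
It remains to get rid of the non-Eisenstein part of the cohomology by enlarging $S$.

\begin{Thm}\label{acyclic}
Let $\ell$ be a regular prime.
For every finite set $S\subseteq\Ban$ there exists a finite set $S'$ with $S\subseteq S'\subseteq\Ban$ such that the map
$$\HH_i(\Gamma_S,\Z_{(\ell)})\too\HH_i(\Gamma_{S'},\Z_{(\ell)})$$
is zero for all $i\geq 1$.
In particular, $\HH_i(\Gamma_{\Ban},\Z_{(\ell)})=0$ for all $i\geq 1$.
\end{Thm}
\begin{proof}
We may assume that $S$ contains a split place.
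Put $\Sigma=S\cup R$ and $N=\Q_\ell/\Z_\ell$.
The algebra $\T^\Sigma$ acts on the complex $C^\bullet(\Z_\ell)$ of Proposition \ref{building} through a finite $\Z_\ell$-algebra.
Let $\m,\n_1,\ldots,\n_d$ be the distinct maximal ideals in the support of its terms.
Since $C^\bullet(N)=C^\bullet(\Z_\ell)\otimes N$, that proposition gives
$$\MS^i(S,N)=\bigoplus_{a=1}^d\MS^i(S,N)_{\n_a}\quad\mbox{for all } i\geq 1.$$
By Theorem \ref{nocongruence} \eqref{ncb} we find for every $a$ a split, banal place $v_a\notin\Sigma$ and $t_a\in\Hec_{v_a}$ such that $t_a-\deg(t_a)$ acts invertibly on the $a$-th summand.
We put $S'=S\cup\{v_1,\ldots,v_d\}$.

The functions in $\Co^{S'}(N)\subseteq\Co^S(N)$ are right invariant under each $G_{v_a}$.
So the image of $\MS^i(S',N)\to\MS^i(S,N)$ is killed by every $t_a-\deg(t_a)$, and hence it is zero for $i\geq 1$.
By \eqref{shapiro} this map is obtained by applying $\Hom(-,N)$ to the map in the statement.
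The first claim follows because $N$ is an injective cogenerator of the category of $\Z_{(\ell)}$-modules.
The second claim follows because homology commutes with directed unions.
\end{proof}

We finally let $\ell$ vary.

\begin{Cor}\label{primes}
Let $S$ be any finite set of places and $i\geq 1$.
The image of $\HH_i(\Gamma_S,\Z)$ in $\HH_i(G(F),\Z)$ is finite.
Every prime divisor $\ell$ of its order satisfies $\varphi(\ell-1)<2n-1$ or divides
$$\operatorname{disc}(E)\cdot h_E\cdot\prod_{r=1}^{n-1}|K_{2r}(\mathcal{O}_E)|\cdot\prod_{w}\Big(q_w\prod_{r=1}^{n}(q_w^r-1)\Big),$$
where $w$ runs through the places of $E$ above $S\cup R$.
\end{Cor}
\begin{proof}
The group $\Gamma_S$ acts properly and cocompactly on the building of $G_S$.
Thus, the image $A$ in question is finitely generated.
A prime $\ell$ which satisfies neither of the two conditions is regular, and all places in $S$ are banal for it.
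Since the map factors through $\HH_i(\Gamma_{\Ban},\Z)$, Theorem \ref{acyclic} shows that $A\otimes\Z_{(\ell)}=0$.
\end{proof}

In the example of the introduction we have $E=\Q(\sqrt{-1})$, $n=3$ and $R=\{2\}$.
The group $K_2(\mathcal{O}_E)$ is trivial (see Tate's appendix to \cite{BT}), and the order of $K_4(\mathcal{O}_E)$ has no prime divisor greater than $3$ (see \cite{DG}).
Since $\varphi(\ell-1)\geq 5$ for all primes $\ell>13$, we obtain \eqref{example}.

\begin{Rem}\label{sharp}
Theorem \ref{acyclic} is false for $G(F)$ in place of $\Gamma_{\Ban}$.
Indeed, let $v$ be a split place with $q_v\equiv 1\bmod\ell$.
The tame symbol defines a class of order $\ell$ in $\HH^2(G_v,\R/\Z)$.
By the main theorem of \cite{PR} the metaplectic kernel of $G$ has no $\ell$-torsion, so this class remains non-zero on $G(F)$.
Hence, $\HH_2(G(F),\Z_{(\ell)})\neq 0$.
\end{Rem}

\end{document}
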